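# Kato's main conjecture in universal families, without large image or level hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fouquet proved that the universal zeta element of a residual modular Galois representation lies in the fundamental line, so that Kato's main conjecture propagates along congruences. He assumes that the residual image contains $\mathrm{SL}_2(\mathbb F_p)$, and he restricts the tame level. We remove both assumptions and weaken the assumption at $p$. We also prove Kato's divisibility integrally for every residually irreducible newform at an odd prime. Finally, we prove the full main conjecture when the residual representation is irreducible, induced from an imaginary quadratic field, and non-scalar at $p$. The main tool is an Euler system bound over an arbitrary complete local ring which uses no Kolyvagin primes.

## 1. Introduction

### 1.1 The conjectures

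Throughout, $p$ is odd and $S$ is a finite set of primes containing $p$. Let $G_S$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $S\cup\{\infty\}$. Let $\mathrm{Fr}_\ell$ be arithmetic Frobenius, $\omega$ the mod $p$ cyclotomic character, and $\Gamma$ the Galois group of the cyclotomic $\mathbb Z_p$-extension.

A *coefficient ring* is a complete Noetherian local ring $A$ with finite residue field $\mathbb F$ of characteristic $p$. Put $\Lambda_A=A[[\Gamma]]=A[[X]]$. For a continuous representation of $G_S$ on a finite free $A$-module $T$, write $\bar T=T\otimes_A\mathbb F$, and let $T^-$ be the $(-1)$-eigenspace of complex conjugation. Put $\mathbf T=T\otimes_A\Lambda_A$, where $G_S$ acts on $\Lambda_A$ by the inverse of the tautological character.

Let $f$ be a newform of weight $k\ge2$, of any level and character. Let $V_f$ be its $p$-adic representation, normalised as in [K]. A *modular lattice* is a stable lattice $T\subset V_f(j)$, $j\in\mathbb Z$, over the integers $\mathcal O$ of a $p$-adic field, with $\bar T$ absolutely irreducible. We also call $T$ a *modular lift* of $\bar T$, allowing extension of $\mathbb F$. For $S$ containing the primes dividing the level, put
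$$\mathbf H^1(T)=H^1(G_S,\mathbf T),\qquad \mathbf H^2(T)=\ker\Big(H^2(G_S,\mathbf T)\to\bigoplus_{\ell\in S\setminus\{p\}}H^2(\mathbb Q_\ell,\mathbf T)\Big).$$
These modules do not depend on $S$. Kato constructs a zeta map $T^-\to\mathbf H^1(T)$. Let $z_T$ be the image of a basis of $T^-$, and define the fractional ideal
$$\mathfrak d(T)=\operatorname{char}\big(\mathbf H^1(T)/\Lambda_{\mathcal O}z_T\big)\cdot\operatorname{char}\big(\mathbf H^2(T)\big)^{-1}.$$
*Kato's main conjecture* $\mathrm{MC}(T)$ asserts that $\mathfrak d(T)=\Lambda_{\mathcal O}$. As $j$ varies, these statements give all components of [K, Conjecture 12.10].

Put
$$P_\ell(T)=\det\big(1-\mathrm{Fr}_\ell\mid \mathbf T[1/p](-1)_{I_\ell}\big),\qquad z_T^S=\prod_{\ell\in S\setminus\{p\}}P_\ell(T)\cdot z_T .$$
Call $(T,S)$ *critical* if $1\le j\le k-1$ and the $S$-partial value $L_S(f^*,k-j)$ is nonzero, where $f^*$ is the conjugate form. By Kato's reciprocity law [K, Theorem 12.5(1)], the dual exponential of $z^S_T|_{X=0}$ is then this $L$-value divided by the period. The *Tamagawa number conjecture* at the chosen prime above $p$, denoted $\mathrm{TNC}(T)$, asserts that $z^S_T|_{X=0}$ is a basis of $\det^{-1}_{\mathcal O}R\Gamma(G_S,T)$. See [F, §2.2].

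Now fix an odd, absolutely irreducible, two-dimensional representation $\bar T$ of $G_S$. It has a modular lift unramified outside $S$ [KW]. Let $R_S$ be its universal deformation ring. The homomorphisms $x:R_S\to\mathcal O_x$ given by modular lifts $T_x$ are the *modular points*. The ring
$$\mathbb T_S=R_S\Big/\bigcap_x\ker x$$
is the big Hecke algebra at sufficiently deep tame level supported on $S$. It carries a universal representation $T_S$. When $\bar T$ is non-scalar at $p$, there is a universal zeta element $z_S\in H^1(G_S,\mathbf T_S)$ interpolating the classes $z^S_{T_x}$. We recall this result of Colmez–Wang and Nakamura in §6.

### 1.2 Previous results

Kato [K, Theorem 12.5] proved that $\mathfrak d(T)$ is integral after inverting $p$, apart from a possible simple pole for weight two forms that are potentially multiplicative at $p$. To control the power of $p$ he assumes that the Galois image contains $\mathrm{SL}_2(\mathbb Z_p)$. What the Kolyvagin method needs is:

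> **(τ)** There is $\tau\in G_{\mathbb Q(\mu_{p^\infty})}$ such that $T/(\tau-1)T$ is free of rank one.

For forms with trivial character, (τ) fails whenever the residual image has order prime to $p$.

Propagation of the main conjecture along congruences was proved under a hypothesis $\mu=0$ in [EPW], [KLP] and [Na]. Following Fouquet–Wan [FW], Fouquet [F] proved it without $\mu=0$, together with the integrality of $z_S$. He assumes:

* **(F1)** The residual image contains $\mathrm{SL}_2(\mathbb F_p)$.
* **(F2)** If $\bar T|_{G_{\mathbb Q_p}}$ is an extension of $\psi$ by $\chi$, then $\chi\psi^{-1}\ne1,\omega^{-1}$.
* **(F3)** Every prime added to the level is odd, and its deformation type is restricted if it is $\pm1$ mod $p$. For instance, ramified principal series are excluded at added primes $\ell\equiv1\pmod p$.

Bullach–Burns [BB] develop Euler system bounds in determinant form over Gorenstein rings, and point out that they apply to deformation rings. Their application to Kato's classes concerns elliptic curves with image containing $\mathrm{SL}_2(\mathbb Z_p)$. The integral main conjectures of [SU], [BCS] and [CLW] also use large image or (τ).

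The recent preprint [O] proves the Birch–Swinnerton-Dyer formula for elliptic curves over $\mathbb Q$ of analytic rank at most one, with no residual hypothesis. One step there is an integrality statement for Kato's class of a non-CM elliptic curve. For such curves, Theorem B below overlaps with that work.

### 1.3 New results

**Theorem A.** *Let $p$ be odd. Let $\bar T$ be an odd, absolutely irreducible, two-dimensional representation of $G_S$ whose restriction to $G_{\mathbb Q_p}$ is not scalar.*

1. *The element $z_S$ lies in $\det^{-1}R\Gamma(G_S,\mathbf T_S)$. Write $\mathcal L_S\in\mathbb T_S[[X]]$ for its coordinate in a basis.*
2. *The following are equivalent:*
   * *(a) $\mathrm{MC}(T)$ holds for one modular lift $T$ of $\bar T$;*
   * *(b) $\mathrm{MC}(T)$ holds for every modular lift of $\bar T$, of any weight and level;*
   * *(c) $\mathcal L_S$ is a unit, that is, the universal main conjecture holds.*
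3. *For any critical modular lift $T$, these statements are also equivalent to $\mathrm{TNC}(T)$.*

This contains the main theorem of [F]; see Remark 6.3. Hypotheses (F1) and (F3) are removed, and (F2) is weakened. We do not assume irreducibility over $\mathbb Q(\mu_p)$, or that $\mathbb T_S$ is Gorenstein.

The condition at $p$ is used only to quote the existence of $z_S$. It is automatic for forms with trivial character. Indeed, their residual determinant on inertia at $p$ is an odd power of $\omega$, whereas that of a scalar representation of $G_{\mathbb Q_p}$ is an even power.

**Theorem B.** *Let $p$ be odd. For every modular lattice $T$,*
$$\operatorname{char}\mathbf H^2(T)\ \text{ divides }\ \operatorname{char}\big(\mathbf H^1(T)/\Lambda_{\mathcal O}z_T\big)\quad\text{in }\Lambda_{\mathcal O}.$$

So residual irreducibility alone suffices for Kato's divisibility, including the $\mu$-invariant.

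**Theorem C.** *In Theorem A, suppose that $\bar T\otimes\bar{\mathbb F}_p$ is induced from an imaginary quadratic field. Then the universal main conjecture holds for every $S$. Moreover $\mathrm{MC}(T)$ holds for every modular lift, and $\mathrm{TNC}(T)$ holds for every critical one.*

The lifts in Theorem C need not have CM, and may have any local type at $p$. We do not prove the main conjecture for general $\bar T$, and we do not treat $p=2$ or reducible $\bar T$.

### 1.4 Method and credits

We use auxiliary primes $q$ at which the Euler factor is a *unit*. At such primes the Euler system relation says only that the zeta element is a norm. We show that twisting by characters of conductor $q$ deforms the matrix of the Galois cohomology complex in every possible first-order direction. The kernel of a generic $n\times(n+1)$ matrix is generated by its vector of maximal minors. A patching argument then forces a norm to be a multiple of that vector.

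Several ideas have precedents.

* Gras [G] observed that norms from auxiliary inert primes would prove the real abelian main conjecture, given a capitulation conjecture.
* The patching is that of Taylor–Wiles [TW], which Fouquet brought to this problem.
* Our Bockstein maps are tame analogues of those describing height pairings in [Ne]. Their evaluation on commutators is in the spirit of Rédei symbols.
* The closest precedent is [O], which uses limits of tame character variables, codimension two arguments and Weierstrass division for $T_pE$.

## 2. The norm theorem

Let $A$ be any coefficient ring, and let $T$ be a finite free representation of $G_S$ over $A$. In §§2–4 we assume:

* **(H1)** $\bar T$ is absolutely irreducible and $\dim\bar T^-=1$.
* **(H2)** There is $\sigma\in G_S$ fixing $\mu_{p^\infty}$ such that $\sigma-1$ is invertible on $\bar T$.

**Lemma 2.1.** *If $\dim\bar T=2$, then (H1) implies (H2).*

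*Proof.* Let $G'$ be the subgroup of $G_S$ fixing $\mu_{p^\infty}$. By Clifford's theorem, $\bar T|_{G'}$ is semisimple. If every element of $G'$ has eigenvalue $1$, then $\bar T|_{G'}\cong1\oplus\det$ by Brauer–Nesbitt. The $G_S$-stable subspace $\bar T^{G'}$ is then nonzero, so it equals $\bar T$. Hence the image of $G_S$ is abelian, contradicting (H1). ∎

The complex $R\Gamma(G_S,\mathbf T)$ is perfect, commutes with derived base change, and has Euler characteristic $-\operatorname{rank}T^-=-1$; see [FK, §1.6] and [Ne, Chapter 4]. We have $H^0(G_S,\bar T)=0$ and $\mathrm{cd}_pG_S\le2$. So its minimal free model has the form
$$\big[\Lambda_A^{n+1}\xrightarrow{\ M\ }\Lambda_A^{n}\big]\quad\text{in degrees }1,2.\tag{1}$$

For an $n\times(n+1)$ matrix $M$, let $m(M)\in\ker M$ be its vector of signed maximal minors. For $n=0$ this means $m(M)=1$. The canonical map
$$\det{}^{-1}R\Gamma(G_S,\mathbf T)\to H^1(G_S,\mathbf T)$$
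sends the standard basis to $\pm m(M)$. If $A$ is reduced and $H^2$ is torsion, this map is injective and is the usual identification of the determinant with a submodule of $H^1$. Theorem A(1) thus says that $z_S=\mathcal L_S\,m(M)$.

Call a prime $q\notin S$ *admissible* if $q\equiv1\pmod p$ and $\mathrm{Fr}_q-1$ is invertible on $\bar T$. By (H2) and Chebotarev's theorem, for each $N$ there are infinitely many admissible primes $q\equiv1\pmod{p^N}$.

For a finite set $Q$ of admissible primes, inflation gives an isomorphism
$$R\Gamma(G_S,\mathbf T)\cong R\Gamma(G_{S\cup Q},\mathbf T).\tag{2}$$
Indeed, its cone is $\bigoplus_{q\in Q}R\Gamma(\mathbb F_q,\mathbf T(-1))[-1]$, which is acyclic because $\mathrm{Fr}_q-1$ is invertible on $\mathbf T(-1)$.

Let $C_Q$ be the maximal $p$-quotient of $\prod_{q\in Q}\operatorname{Gal}(\mathbb Q(\mu_q)/\mathbb Q)$. Let $\mathbf T[C_Q]$ be the twist of $\mathbf T$ over $\Lambda_A[C_Q]$ by the inverse tautological character. We call $z\in H^1(G_S,\mathbf T)$ a *tame norm* if, for every such $Q$, it lies in the image of the augmentation map
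$$H^1(G_{S\cup Q},\mathbf T[C_Q])\to H^1(G_{S\cup Q},\mathbf T)=H^1(G_S,\mathbf T).$$
By Shapiro's lemma this map is corestriction. Euler factors at admissible primes are units. So the bottom Iwasawa class of an Euler system is a tame norm, once $S$ contains the primes excluded from the system.

**Theorem 2.2.** *Assume (H1) and (H2). If $z$ is a tame norm, there is a distinguished polynomial $D\in A[X]$ such that $Dz\in\Lambda_A\,m(M)$.*

Here distinguished means monic, with all other coefficients in $\mathfrak m_A$.

## 3. Tame Bockstein maps

Put $\Omega=\mathbb F[[X]]$, $\kappa=\mathbb F((X))$ and $\bar{\mathbf T}=\bar T\otimes_{\mathbb F}\Omega$. Let $\bar M$ be the reduction of $M$ to $\Omega$. Then $H^1(G_S,\bar{\mathbf T})=\ker\bar M$ is free over $\Omega$, and $H^2(G_S,\bar{\mathbf T})=\operatorname{coker}\bar M$. Put
$$\mathcal H=\operatorname{Hom}_\Omega\big(H^1(G_S,\bar{\mathbf T}),H^2(G_S,\bar{\mathbf T})\big).$$

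For each admissible $q$, choose a character $\chi_q:G_{S\cup\{q\}}\to\mathbb Z/p$ of conductor $q$. By (2), cup product with $\chi_q$ defines an element $\beta_q\in\mathcal H$. Let $\mathcal B_N$ be the $\Omega$-span of the $\beta_q$ for admissible $q\equiv1\pmod{p^N}$.

**Proposition 3.1.** *There is a nonzero $t\in\Omega$ such that $t\mathcal H\subset\mathcal B_N$ for all $N\ge1$.*

*Proof.* Choose cocycles $c_1,\dots,c_s$ representing a basis of $H^1(G_S,\bar{\mathbf T})$. Put
$$U=\bar{\mathbf T}^{\,s},\qquad c=(c_1,\dots,c_s)\in Z^1(G_S,U),\qquad W=\operatorname{Hom}_{\rm cts}(U,\mu_p).$$
Evaluation on the basis identifies $\mathcal H$ with $H^2(G_S,U)$, and $\beta_q$ with $\chi_q\cup c$. Write $\langle\ ,\ \rangle:U\times W\to\mu_p$ for evaluation, with $\mu_p$ written additively. It satisfies $\langle\lambda a,w\rangle=\langle a,\lambda w\rangle$ for $\lambda\in\Omega$.

**Step 1: constants independent of $N$.** Let $H\subset G_S$ be the subgroup acting trivially on $\bar T$ and on $\mu_{p^\infty}$. It acts trivially on $U$ and $W$. Hence a cocycle $a$ of $G_S$ with values in either module restricts to a homomorphism on $H$, and $a(ghg^{-1})=g\,a(h)$ for $g\in G_S$, $h\in H$.

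Choose $\delta\in G_S$ acting trivially on $\bar T$ and $\mu_p$, with nontrivial image in $\Gamma$. It is central in $G_S/H$. It acts on $\bar{\mathbf T}$ by a scalar $u\in\Omega^\times$, and on $W$ by $u^{-1}$. Since $\Gamma$ is torsion free and embeds in $\Omega^\times$, we have $u^2\neq1$. We record three facts.

*(i) If a cocycle $a$ with values in $\bar{\mathbf T}$ or $W$ vanishes on $H$, then $u-1$ kills its class.*

Indeed, $a(\delta g)=a(g\delta)$ gives $(\delta-1)a(g)=(g-1)a(\delta)$.

*(ii) There is $t_1\ne0$ such that the $\Omega$-span $Y$ of $c(H)$ contains $t_1U$.*

The module $Y$ is $G_S$-stable, and $\bar{\mathbf T}\otimes\kappa$ is absolutely irreducible. Suppose $Y\otimes\kappa\neq U\otimes\kappa$. By semisimplicity and Schur's lemma, there are $\lambda_i\in\Omega$, not all zero, such that $\sum\lambda_ic_i$ vanishes on $H$. By (i), this contradicts the linear independence of the classes $[c_i]$.

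*(iii) There is $t_2\ne0$ killing $W^{G_v}$ for every $v\in S$, where $G_v=G_{\mathbb Q_v}$.*

The group $G_v$ has open image in $\Gamma$. So it contains an element acting on $W$ by a scalar $u_v\ne1$. Take $t_2=\prod_v(u_v-1)$.

We will show that $t=t_1t_2(u-1)(u-u^{-1})$ has the required property.

**Step 2: duality.** By Poitou–Tate duality, the Pontryagin dual of $H^2(G_S,U)$ is the compactly supported cohomology group $H^1_c(G_S,W)$. See [Ne, §§5.3–5.4], and [Mi, I.4] for the cochain description. The real place plays no role because $p$ is odd.

A class $\xi\in H^1_c(G_S,W)$ is represented by a cocycle $d\in Z^1(G_S,W)$ and elements $w_v\in W$, for $v\in S$, with $d|_{G_v}=\partial w_v$. Let $b\in Z^2(G_S,U)$. Since $H^3(G_S,\mu_p)=0$, we can write $b\cup d=\partial\phi$. Up to a universal sign, the duality pairing is
$$(b,\xi)=\sum_{v\in S}\operatorname{inv}_v\big(b\cup w_v-\phi\big).\tag{3}$$

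The submodule $\mathcal B_N$ is closed in $\mathcal H$. It therefore suffices to prove that $t\xi=0$ whenever $\xi$ is orthogonal to $\mathcal B_N$. Fix such a $\xi=(d,(w_v))$.

**Step 3: a formula for $(\beta_q,\xi)$.** On $G_v$ we have $c\cup d=-\partial(c\cup w_v)$. The map
$$H^2(G_S,\mu_p)\to\bigoplus_{v\in S}H^2(\mathbb Q_v,\mu_p)$$
is injective, by the Hasse principle for the Brauer group and the vanishing of $\operatorname{Pic}\mathbb Z[1/S]$. So $c\cup d=\partial e$ for a continuous cochain $e:G_S\to\mu_p$. Explicitly,
$$e(gg')=e(g)+g\,e(g')-\langle c(g),g\,d(g')\rangle.\tag{4}$$

Let $F_N=\mathbb Q(\mu_{p^N},\ell^{1/p}:\ell\in S)$. Let $\mathcal U\subset G_S$ be the open set of $g$ that fix $F_N$ and for which $g-1$ is invertible on $\bar T$. For such $g$, the operator $g-1$ is bijective on $W$. Define
$$\Phi(g)=e(g)+\big\langle c(g),\,g(g-1)^{-1}d(g)\big\rangle\qquad(g\in\mathcal U).$$
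This function is locally constant, because $d$ takes values in a finite submodule $W[X^a]$.

Let $q\notin S$ be a prime with a Frobenius element $\mathrm{Fr}_q\in\mathcal U$, and use the corresponding decomposition group $G_q$. Then $q$ is admissible and $q\equiv1\pmod{p^N}$. Every $\ell\in S$ is a $p$-th power modulo $q$, so $\chi_q$ vanishes on $G_v$ for all $v\in S$.

Put $w_q=(\mathrm{Fr}_q-1)^{-1}d(\mathrm{Fr}_q)$, so that $d|_{G_q}=\partial w_q$. The pairing (3) is unchanged if we inflate to $G_{S\cup\{q\}}$ and adjoin $w_q$. This is because the extra local term is inflated from $G_q/I_q\cong\hat{\mathbb Z}$, and so vanishes.

We may therefore compute $(\beta_q,\xi)$ over $S\cup\{q\}$, using $b=\chi_q\cup c$ and $\phi=-\chi_q\cup e$. Let $\eta_v=e+c\cup w_v$, which is a cocycle on $G_v$. We obtain
$$0=(\beta_q,\xi)=\sum_{v\in S\cup\{q\}}\operatorname{inv}_v(\chi_q\cup\eta_v)=\operatorname{inv}_q(\chi_q\cup\eta_q).$$

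Here $\eta_q:G_q\to\mu_p$ is an unramified homomorphism with $\eta_q(\mathrm{Fr}_q)=\Phi(\mathrm{Fr}_q)$. By local duality, the ramified character $\chi_q$ pairs nontrivially with every nonzero unramified class. Hence $\Phi(\mathrm{Fr}_q)=0$. By Chebotarev's theorem, $\Phi=0$ on $\mathcal U$.

**Step 4: commutators.** Replace the element $\sigma$ of (H2) by $\sigma^p$. It still satisfies (H2), since $\sigma^p-1=(\sigma-1)^p$ on $\bar T$. It now fixes $F_N$, so $\sigma\in\mathcal U$.

Let $h,h'\in H$ and $y=hh'h^{-1}h'^{-1}$. Then $y$ fixes $F_N$, acts trivially on $U$ and $W$, and satisfies $c(y)=d(y)=0$. So $y\sigma\in\mathcal U$, and (4) gives $\Phi(y\sigma)=\Phi(\sigma)+e(y)$. Hence $e(y)=0$.

On the other hand, applying (4) to $hh'=y\cdot h'h$ gives
$$e(y)=\langle c(h'),d(h)\rangle-\langle c(h),d(h')\rangle .$$
The same argument applies to $\lambda\xi$ for every $\lambda\in\Omega$, since $\lambda\xi$ is also orthogonal to $\mathcal B_N$. We conclude that all the forms
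$$B_\lambda(h,h')=\langle c(h),\lambda\,d(h')\rangle$$
on $H\times H$ are symmetric.

**Step 5: conclusion.** Conjugation by $\delta$ multiplies $c|_H$ by $u$ and $d|_H$ by $u^{-1}$. Using symmetry twice,
$$B_{\lambda u}(h,h')=B_\lambda(\delta h\delta^{-1},h')=B_\lambda(h',\delta h\delta^{-1})=B_{\lambda u^{-1}}(h',h)=B_{\lambda u^{-1}}(h,h').$$
So $(u-u^{-1})d(h')$ is orthogonal to $Y$, for every $h'\in H$. By (ii), the cocycle $t_1(u-u^{-1})d$ vanishes on $H$. By (i), the class $(u-1)t_1(u-u^{-1})\xi$ maps to zero in $H^1(G_S,W)$. The kernel of $H^1_c(G_S,W)\to H^1(G_S,W)$ is a quotient of $\bigoplus_{v\in S}W^{G_v}$. By (iii), $t\xi=0$. ∎

## 4. Proof of the norm theorem

**Lemma 4.1.** *Let $B$ be a Noetherian local ring with residue field $\kappa$. Let $\mathsf M$ be an $n\times(n+1)$ matrix over $B[[x]]=B[[x_1,\dots,x_r]]$. Write its image over $\kappa[[x]]$ as $\mathsf M_0+\sum x_i\mathsf M_i+\cdots$. Suppose that the maps induced by $\mathsf M_1,\dots,\mathsf M_r$ span $\operatorname{Hom}_\kappa(\ker\mathsf M_0,\operatorname{coker}\mathsf M_0)$. Then $\ker\mathsf M=B[[x]]\,m(\mathsf M)$.*

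*Proof.* The hypothesis and the conclusion are both invariant under invertible row and column operations over $B[[x]]$. After splitting off an identity block, we may assume $\mathsf M_0=0$. The case $n=0$ is trivial, so let $n\ge1$.

The hypothesis now says that the linear terms of the $n(n+1)$ entries are linearly independent over $\kappa$. After a change of variables in $\kappa[[x]]$, the reduced entries are therefore distinct variables.

Write $m(\mathsf M)=(m_0,\dots,m_n)$. The images of $m_0$ and $m_1$ are non-associate irreducible polynomials in those variables. So they form a regular sequence in the polynomial ring, and hence in $\kappa[[x]]$. Since $B[[x]]$ is flat over $B$, the pair $m_0,m_1$ is a regular sequence in $B[[x]]$, by [Ma, Corollary to Theorem 22.5].

Suppose $\mathsf Mv=0$. Cramer's rule gives $m_iv_j=m_jv_i$ for all $i,j$. From $m_1v_0=m_0v_1$ we get $v_0=am_0$ for some $a$. Then $m_0(v_j-am_j)=0$ for every $j$, so $v=a\,m(\mathsf M)$. ∎

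*Proof of Theorem 2.2.* Choose $r\ge1$ such that $\mathcal H$ is generated by $r$ elements. As $\Omega$ is a discrete valuation ring, every $\mathcal B_N$ is also generated by $r$ elements. By Nakayama's lemma, for each $N$ there is a set $Q_N=\{q_{N,1},\dots,q_{N,r}\}$ of admissible primes congruent to $1$ mod $p^N$ such that the $\beta_{q_{N,i}}$ generate $\mathcal B_N$.

Let $\mathcal R=\Lambda_A[[x_1,\dots,x_r]]$, with maximal ideal $\mathfrak M$. Sending $1+x_i$ to a generator of the $i$-th cyclic factor gives
$$\Lambda_A[C_{Q_N}]=\mathcal R/I_N,\qquad I_N=\big((1+x_i)^{p^{N_i}}-1\big)_{i},\quad N_i\ge N.$$
The ideal $I_N$ is contained in each of $\mathfrak M^N$, $(x)$ and $\mathfrak m_A\mathcal R+(x)^2$.

Take a minimal free model of $R\Gamma(G_{S\cup Q_N},\mathbf T[C_{Q_N}])$. By base change, (2), and uniqueness of minimal models, its reduction modulo $(x)$ is isomorphic to (1). Lift the bases of (1), and lift the resulting differential to a matrix $M_N$ over $\mathcal R$. Since $z$ is a tame norm, there is $z_N\in\mathcal R^{n+1}$ with
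$$M_N|_{x=0}=M,\qquad z_N|_{x=0}=z,\qquad M_Nz_N\equiv0\pmod{I_N}.$$

Write $M_N\equiv\bar M+\sum_i x_iM_{N,i}$ modulo $\mathfrak m_A\mathcal R+(x)^2$, with $M_{N,i}$ a matrix over $\Omega$. Modulo the same ideal, the representation $\mathbf T[C_{Q_N}]$ is an extension of $\bar{\mathbf T}$ by $\bigoplus_ix_i\bar{\mathbf T}$. We compute the $i$-th component of its connecting map in two ways.

* On cochains, it is cup product with a nonzero $\mathbb F_p$-multiple of $\chi_{q_{N,i}}$.
* On the free model, it is the map $\ker\bar M\to\operatorname{coker}\bar M$ induced by $M_{N,i}$.

So the images of $M_{N,1},\dots,M_{N,r}$ in $\mathcal H$ span $\mathcal B_N$, which contains $t\mathcal H$.

The ring $\mathcal R$ is compact and metrisable. Pass to a subsequence along which $(M_N,z_N)$ converges, say to $(M_\infty,z_\infty)$. Then
$$M_\infty|_{x=0}=M,\qquad z_\infty|_{x=0}=z,\qquad M_\infty z_\infty=0.$$
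The span of the limits $M_{\infty,i}$ in $\mathcal H$ still contains $t\mathcal H$. To see this, express a given element of $t\mathcal H$ at each level $N$, and take a convergent subsequence of the coefficient vectors in $\Omega^r$. Hence the $M_{\infty,i}$ span
$$\mathcal H\otimes_\Omega\kappa=\operatorname{Hom}_\kappa\big(\ker(\bar M\otimes\kappa),\operatorname{coker}(\bar M\otimes\kappa)\big).$$

Let $B$ be the localisation of $\Lambda_A$ at the prime ideal $\mathfrak m_A\Lambda_A$. Its residue field is $\kappa$. Apply Lemma 4.1 to the image of $M_\infty$ under $\mathcal R\to B[[x]]$. We get $z_\infty\in B[[x]]\,m(M_\infty)$, and setting $x=0$ gives $z\in B\,m(M)$.

So $Dz\in\Lambda_A\,m(M)$ for some $D\in\Lambda_A\setminus\mathfrak m_A\Lambda_A$. By Weierstrass preparation over $A$, we may take $D$ distinguished. ∎

## 5. A single newform

Let $T\subset V_f(j)$ be a modular lattice, let $\varpi$ be a uniformiser of $\mathcal O$, and put $\Lambda=\Lambda_{\mathcal O}$. All stable lattices in $V_f(j)$ are homothetic, so Kato's results for his geometric lattice apply to $T$. We use the following.

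* **(K1)** [K, Theorems 12.4 and 12.5(2)] The module $\mathbf H^2(T)$ is torsion, and $z_T\ne0$.
* **(K2)** [K, Theorem 12.5(3)] We have $\mathfrak d(T)\subset\Lambda[1/p]$, except possibly when $k=2$ and $f$ is not potentially of good reduction at $p$.
* **(K3)** [K, Theorem 12.6 and Example 13.3] A submodule of finite index in $\Lambda z_T$ is generated by bottom Iwasawa classes of integral Euler systems for $T$. Each of these systems excludes only finitely many primes.

By Lemma 2.1, $T$ satisfies (H1) and (H2).

**Lemma 5.1.** *Let $M$ be the matrix (1) for $(T,S)$. Then $m(M)\ne0$, and $z_T^S=\alpha\,m(M)$ for a generator $\alpha$ of $\mathfrak d(T)$. Moreover, each $P_\ell(T)$ is prime to $\varpi$.*

*Proof.* For $\ell\ne p$, local duality gives $H^2(\mathbb Q_\ell,\mathbf T)=\mathbf T(-1)_{G_\ell}$. This module is finitely generated over $\mathcal O$, since $G_\ell$ has open image in $\Gamma$. Its characteristic ideal is generated by $P_\ell(T)$, which is therefore prime to $\varpi$.

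By Poitou–Tate duality and irreducibility of $\bar T$, the map defining $\mathbf H^2(T)$ is surjective. By (K1), $\operatorname{coker}M$ is torsion, with characteristic ideal
$$(\theta)=\operatorname{char}\mathbf H^2(T)\cdot\prod_{\ell\in S\setminus\{p\}}P_\ell(T).$$

Localising at height one primes shows that $\theta$ is the greatest common divisor of the maximal minors of $M$. Write $m(M)=\theta b$. The entries of $b$ have no common factor, and $\Lambda$ is factorial, so $\mathbf H^1(T)=\ker M=\Lambda b$. Writing $z_T$ in the basis $b$ proves the lemma. ∎

**Proposition 5.2.** *The fractional ideal $\mathfrak d(T)$ has non-negative valuation at $\varpi$.*

*Proof.* By (K3), some Euler system has bottom class $az_T$ with $a\in\Lambda$ and $\varpi\nmid a$. Enlarge $S$ to contain the primes excluded from this system. Then $az_T$ is a tame norm, and so is its multiple $az_T^S$. Theorem 2.2 and Lemma 5.1 give $Da\alpha\in\Lambda$ for a distinguished $D$. Both $D$ and $a$ are prime to $\varpi$. ∎

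With (K2), this proves Theorem B outside the exceptional weight two case. That case is treated at the end of §6.

## 6. The universal family

We quote the following result.

**Theorem Z** (Colmez–Wang [CW]; Nakamura [Na]). *Let $\bar T$ be as in Theorem A. For every $S$ outside which $\bar T$ is unramified, there is a $\mathbb T_S$-linear map $T_S^-\to H^1(G_S,\mathbf T_S)$ whose specialisation at each modular point $x$ is Kato's zeta map multiplied by $\prod_{\ell\in S\setminus\{p\}}P_\ell(T_x)$.*

For odd $p$, our hypotheses on $\bar T$ are the condition called "générique" in [CW]. Nakamura's construction over the Hecke algebra assumes that $p\ge5$, that $\bar T|_{G_{\mathbb Q_p}}$ has only scalar endomorphisms, and that it is not a twist of an extension of $\omega^{\pm1}$ by $1$. Fouquet uses the same input under (F2). Our proof of Theorem A applies to any odd absolutely irreducible $\bar T$ for which the conclusion of Theorem Z holds.

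Fix a basis $\gamma$ of $T_S^-$, and let $z_S$ be its image. Let $M$ be the matrix (1) for $T_S$. Then $H^1(G_S,\mathbf T_S)\subset\mathbb T_S[[X]]^{n+1}$. So a cohomology class is determined by its specialisations at modular points.

**Lemma 6.1.** *The class $z_S$ is a tame norm.*

*Proof.* Let $Q$ be a finite set of admissible primes, and put $S'=S\cup Q$. The twist $T_S[C_Q]$ is a deformation of $\bar T$, so it defines a map $R_{S'}\to\mathbb T_S[C_Q]$.

Consider the homomorphisms $(x,\chi)$ on $\mathbb T_S[C_Q]$, where $x$ is a modular point and $\chi$ is a character of $C_Q$. They are jointly injective. Each gives a modular point of $R_{S'}$, since a Dirichlet twist of a modular representation is modular. Hence our map factors through $\mathbb T_{S'}$.

Push forward the zeta map for $S'$ along this map, and evaluate it at $\gamma\otimes1$. This gives a class in $H^1(G_{S'},\mathbf T_S[C_Q])$. Its augmentation specialises to $z^{S'}_{T_x}$ at every modular point $x$ of $\mathbb T_S$. The augmentation therefore equals
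$$\prod_{q\in Q}\det\big(1-\mathrm{Fr}_q\mid\mathbf T_S(-1)\big)\cdot z_S .$$
The determinants are units, because the primes are admissible. ∎

**Lemma 6.2.** *An element of $\mathbb T_S$ which vanishes at all modular points of weight $k>2$ is zero.*

*Proof.* This is standard. Let $a\in R_S$ lift the element, and let $x$ correspond to $V_f(j)$, with $f$ of weight two and level $N_f$. After twisting the deformation problem, we may assume $j=0$.

Let $\mathcal E$ be the normalised Eisenstein series of level one and weight $w=p-1$, or $w=4$ if $p=3$. Then $\mathcal E\equiv1\pmod p$. The form $f\mathcal E^{p^\nu}$ has weight $2+wp^\nu$. Modulo $p^\nu$ it is an eigenform for the Hecke operators $T_\ell$, $\ell\notin S$, with the eigenvalues of $f$.

So it defines a map $\mathfrak h\to\mathcal O_x/p^\nu$, where $\mathfrak h$ is a local factor of the reduced Hecke algebra generated by these operators in weight $2+wp^\nu$ and level $N_f$. By [Ca], there is a map $R_S\to\mathfrak h$ matching Frobenius traces with Hecke operators, and traces topologically generate $R_S$. The composite $R_S\to\mathcal O_x/p^\nu$ is therefore $x$ modulo $p^\nu$.

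By hypothesis $a$ maps to zero in $\mathfrak h$. Hence $x(a)\equiv0\pmod{p^\nu}$ for every $\nu$. ∎

*Proof of Theorem A.* (1) By Lemma 2.1, Lemma 6.1 and Theorem 2.2, we have
$$Dz_S=\Theta\,m(M)$$
with $D\in\mathbb T_S[X]$ distinguished and $\Theta\in\mathbb T_S[[X]]$. Weierstrass division gives $\Theta=D\mathcal L_S+\Theta_0$, where $\Theta_0$ is a polynomial of degree less than $\deg D$.

Let $x$ be a modular point of weight greater than two. Lemma 5.1 gives $x(\Theta)=x(D)\alpha_x$, where $\alpha_x$ generates $\mathfrak d(T_x)$. By (K2), $\alpha_x\in\mathcal O_x[[X]][1/p]$. Hence $p^\nu x(\Theta_0)$ is divisible by $x(D)$ in $\mathcal O_x[[X]]$ for some $\nu$. Uniqueness in Weierstrass division forces $x(\Theta_0)=0$.

By Lemma 6.2, $\Theta_0=0$. A distinguished polynomial is not a zero divisor, so
$$z_S=\mathcal L_S\,m(M).\tag{5}$$
The element $\mathcal L_S$ is unique, because $m(M)$ is nonzero at every modular point.

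(2) Specialise (5) at any modular point $x$ and use Lemma 5.1. This gives
$$\mathfrak d(T_x)=\big(x(\mathcal L_S)\big).\tag{6}$$
The map $\mathbb T_S[[X]]\to\mathcal O_x[[X]]$ is local. So, for each $x$, $\mathrm{MC}(T_x)$ holds if and only if $\mathcal L_S$ is a unit.

There is a modular point for the smallest possible $S$, and it remains a modular point for all larger $S$. Hence (c) does not depend on $S$. Every modular lift is unramified outside some $S$, which proves (2).

(3) Suppose $(T_x,S)$ is critical. Specialise (5) at $x$ and $X=0$. The left side is nonzero by the reciprocity law, so the specialisation of $m(M)$ is nonzero. Therefore $H^2(G_S,T_x)$ is finite, and that specialisation is a basis of $\det^{-1}R\Gamma(G_S,T_x)$. So $\mathrm{TNC}(T_x)$ holds exactly when $x(\mathcal L_S)|_{X=0}$ is a unit, which is equivalent to (c). ∎

*End of the proof of Theorem B.* Suppose $k=2$ and $f$ is not potentially of good reduction at $p$. Then $V_f|_{G_{\mathbb Q_p}}$ is a twist of an extension of the trivial character by the cyclotomic character. Since $\omega\ne1$, the representation $\bar T$ is not scalar at $p$. So $\mathfrak d(T)$ is integral by (6). ∎

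**Remark 6.3.** Identity (5) survives every local base change $\mathbb T_S[[X]]\to B$, and the image of $\mathcal L_S$ in $B$ is a unit exactly when $\mathcal L_S$ is.

Fouquet's Hecke algebra of a given tame level is a quotient of $\mathbb T_S[[X]]/(X)$. His trivialisation sends the inverse of his fundamental line to the ideal generated by the image of $\mathcal L_S$. So Theorem A gives his inclusion and his equivalences at every tame level.

Other base changes include Hida's Hecke algebras, and the group rings $\mathcal O_x[\operatorname{Gal}(F/\mathbb Q)]$ for abelian $p$-extensions $F$ unramified outside $S$. These group rings can introduce ramified principal series at primes $\ell\equiv1\pmod p$, which (F3) excludes.

## 7. The dihedral case

We use the following theorem of Burungale–Flach. It rests on the main conjecture for imaginary quadratic fields [Ru], [JLK].

> Let $K$ be imaginary quadratic. Let $J/K$ be an abelian variety with $\operatorname{End}_KJ=\mathcal O_L$, where $L$ is a CM field of degree $2\dim J$. If $L(J/K,1)\ne0$, then the $\mathcal O_L$-equivariant Birch–Swinnerton-Dyer formula holds for $J$ [BF, Theorem 1.2].

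By [BF, Proposition 2.1], the $p$-part of this formula is the Tamagawa number conjecture for $h^1(J)(1)$ with coefficients in $\mathcal O_L$, in the determinant and dual exponential form of §1.1.

*Proof of Theorem C.* By Theorem A, it suffices to find one critical modular lift, of any level, for which TNC holds. After enlarging $\mathbb F$, write $\bar T=\operatorname{Ind}_K^{\mathbb Q}\bar\psi$.

Take any weight two newform $g_0$ with CM by $K$. Then $V_{g_0}(1)=\operatorname{Ind}_K^{\mathbb Q}\psi_0$ for a $p$-adic character $\psi_0$. Twist $\psi_0$ by the Teichmüller lift of $\bar\psi\bar\psi_0^{-1}$, which has finite order. This gives a weight two CM newform $g$ and a lattice $T\subset V_g(1)$ lifting $\bar T$.

Twisting further by a finite order character of $\Gamma$ does not change $\bar T$. By Rohrlich's theorem [K, Theorem 13.5], all but finitely many such twists have nonzero central value. We may therefore assume $L(g^*,1)\ne0$. By Shimura's algebraicity theorem, the same holds for all Galois conjugates of $g$. Reciprocal Euler factors of weight two forms do not vanish at $s=1$. So $(T,S)$ is critical for any $S$ containing $p$ and the primes dividing the level of $g$.

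Let $F$ be the coefficient field of $g$, let $A_g$ be its abelian variety, and put $L=FK$. Let $J$ be a simple factor of $A_g$ over $K$. It has CM by $L$, and after an isogeny $\operatorname{End}_KJ=\mathcal O_L$; see the introduction of [BF]. With the $L$-action suitably normalised,
$$h^1(\operatorname{Res}_{K/\mathbb Q}J)\cong h^1(A_g)\otimes_FL .$$
Indeed, both sides have the Galois representations induced from the Hecke character of $g$, so Faltings' isogeny theorem applies.

In particular $L(J/K,1)\neq0$, and the Tamagawa number conjecture holds for $h^1(J)(1)$. That conjecture is invariant under restriction of scalars (by Shapiro's lemma), change of lattice, and extension of coefficients. Hence $\mathrm{TNC}(T)$ holds. ∎

**Corollary 7.1.** *Let $E/\mathbb Q$ be an elliptic curve, and let $p$ be an odd prime such that $E[p]$ is irreducible.*

1. *Suppose the mod $p$ image lies in the normaliser of a non-split Cartan subgroup. Then Kato's main conjecture holds for $E$, whatever its rank and its reduction at $p$. It also holds for every modular lift of $E[p]$.*
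2. *Suppose $L(E,1)\ne0$. Then the $p$-part of the Birch–Swinnerton-Dyer formula for $E$ is equivalent to the universal main conjecture for $E[p]$.*

*Proof.* Since $E[p]$ is odd and irreducible, it is absolutely irreducible. Its determinant is $\omega$, so it is not scalar at $p$.

In case (1), complex conjugation has eigenvalues $1$ and $-1$, so it does not lie in the non-split Cartan subgroup. Hence $E[p]\otimes\mathbb F_{p^2}$ and all its Tate twists are induced from an imaginary quadratic field. Theorem C applies.

In case (2), $\mathrm{TNC}(T_pE)$ is the $p$-part of the Birch–Swinnerton-Dyer formula [F, §2.2]. Apply Theorem A(3). ∎

For $p=3,5,7$ the modular curve $X_{\rm ns}^+(p)$ is isomorphic to $\mathbb P^1_{\mathbb Q}$. So part (1) covers infinitely many non-CM $j$-invariants, and (τ) fails for all of them. Granting the preprint [O], part (2) gives the universal main conjecture for every irreducible $E[p]$ with $L(E,1)\ne0$. No other statement in this paper depends on [O].
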